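\documentclass{amsart}
\usepackage{amssymb}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\Aff{\mathbb A}
\newcommand\DD{\mathbb D}
\newcommand\GR{\mathcal G}
\newcommand\HH{\mathbf H}
\newcommand\dsc{\mathfrak d}
\newcommand\II{\mathrm{II}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\dist{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title[Groupoids and singular varieties]{Groupoids and pseudodifferential operators on singular algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Fubini--Study metric of an arbitrary complex projective variety is conformal to the metric of a Lie manifold. The conformal weight is comparable to the curvature scale, and no larger weight is possible. The resulting Lie algebroid is integrated by a Hausdorff, amenable groupoid whose boundary fibers are the rescaled limits of the variety. This gives an algebra of pseudodifferential operators on every projective variety, with necessary and sufficient Fredholm conditions. The construction also applies to real algebraic varieties and to their degenerations. As an application, we determine when the Laplacian satisfies Kondratiev's isomorphism theorem.
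\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Elliptic equations on a singular space are often studied by trading the singularities for ends. On a cone, the metric $dr^2+r^2g_0$ becomes cylindrical after division by $r^2$. The operator $r^2\Delta$ is a polynomial in vector fields tangent to the boundary $r=0$, and its Fredholm properties on weighted Sobolev spaces are determined by a model operator on the exact cone \cite{Kon}. Similar theories exist for edges, polyhedral domains, and iterated edges \cite{Ma,AIN,ALMP,DLR}.

These examples lead to the notion of a {\em Lie manifold} \cite{ALN1}. It consists of a compact manifold with corners $M$ and a Lie algebroid $A\to M$ whose anchor is tangent to all faces and is an isomorphism over the interior. A metric on $A$ gives a complete metric on the interior. A groupoid integrating $A$ gives an algebra of pseudodifferential operators containing the geometric operators of that metric \cite{NWX}.

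The program of quantizing Lie algebras of vector fields on resolutions of singular spaces is due to Melrose \cite{Me}. Nistor's work on the integration of Lie algebroids \cite{Ni} was aimed at carrying it out for complex algebraic varieties. That paper supposes that a suitable resolution is given, describes a class of candidate algebroids, and leaves open which algebra should be associated to a variety. The Lie algebroid of a Lie manifold is now known to be always integrable \cite{De,CF}, and the corresponding calculus was constructed in \cite{ALN2}. What has been missing is the Lie manifold itself. The metric induced on a variety is in general not of iterated edge type, since it has thin necks at many different scales.

In this paper we construct the Lie manifold for every variety. Let $X\subset\PP^\nu$ be an irreducible complex projective variety of dimension $k\ge1$. Let $X_0$ be the set of smooth points of its normalization at which the map to $\PP^\nu$ is an immersion. If $X$ is normal, then $X_0$ is the regular part of $X$. The Fubini--Study metric induces a metric $g$ on $X_0$, whose {\em curvature scale} is
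$$
R_X(x)=\sup\{\,s\in(0,1] : B(x,s)\Subset X_0\ \text{ and }\ |\Rm|\le s^{-2}\text{ on }B(x,s)\,\}.
$$
We write $u\asymp v$ if $u/v$ lies between two positive constants.

\begin{theorem}\label{T.main}
The manifold $X_0$ is the interior of a Lie manifold $(M,A)$ with the following properties.

(i) The map $X_0\to\PP^\nu$ extends smoothly to $M$. There is a product $\rho$ of positive integer powers of boundary defining functions such that $\rho^{-2}g$ extends to a smooth metric on $A$.

(ii) We have $\rho\asymp R_X$. The weight $\rho'$ of any other Lie manifold satisfying (i) is at most a constant multiple of $\rho$.

(iii) The algebroid $A$ is integrated by a Hausdorff, amenable groupoid $\GR$ that equals $X_0\times X_0$ over the interior. The fibers $\GR_x$, $x\in\partial M$, are the {\em bubbles} of $X$, that is, the pointed limits of $(X_0,\rho(x_j)^{-2}g,x_j)$ as $x_j$ leaves every compact subset of $X_0$. Each is immersed, with bounded multiplicity, in an algebraic set of its own dimension.

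(iv) An operator $P\in\Psi^m(\GR)$ is Fredholm from $\rho^aH^s$ to $\rho^aH^{s-m}$ exactly when it is elliptic and the operators it induces on all bubbles are invertible between the corresponding weighted spaces.
\end{theorem}

Here $H^s$ is the Sobolev space of $\rho^{-2}g$. The algebra contains $\rho(d+d^*)$, $\rho(\bar\partial+\bar\partial^*)$, and $\rho^2\Delta$, and each of them induces the operator of the same name on every bubble.

The size of the weight is essential. One obtains Lie manifolds cheaply by resolving the Gauss map and taking for the weight a very high power of the boundary defining functions. The boundary models of the Laplacian are then flat Laplacians on $\RR^{2k}$, so it is never Fredholm. Part (ii) gives a precise answer to the question left open in \cite{Ni}, namely that there is a largest weight. The space $M$ depends on choices, but the weighted Sobolev spaces and, up to scale, the bubbles depend only on $(X_0,g)$. We do not assert that the orbits in each face of $M$ form a fibration.

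We prove the resolution and integration theorems for compact real algebraic varieties and for algebraic families of them (Theorems \ref{T.res} and \ref{T.int}). For families we obtain a criterion for an elliptic operator to remain uniformly invertible as the variety degenerates (Theorem \ref{T.lim}).

The boundary operators in (iv) need not be invertible. For the scalar Laplacian near the energy weight, we determine exactly what happens. A bubble is called {\em cylindrical} if it contains a cylinder $\CC^{k-1}\times\mathcal C$ over a curve; see Definition \ref{D.cyl} for the precise condition.

\begin{theorem}\label{T.lap}
The following are equivalent.

(a) No bubble of $X$ is cylindrical.

(b) There is $C>0$ such that $\int\rho^{-2}|u|^2\le C\int(|du|^2+|u|^2)$ for all $u\in C_c^\infty(X_0)$, the norms and integrals being those of $g$.

(c) The map $\Delta+1:\rho^aH^{s+1}\to\rho^{a-2}H^{s-1}$ is an isomorphism for all $s$ and all $a$ near $1-k$.
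\end{theorem}

The construction of $M$ goes as follows. We add a scale variable $\lambda$ and record the discriminants of the coordinate projections, magnified by $\lambda^{-1}$ about the given point, as points of a projective space. Discriminants do not tell which sheet of the variety is ramified. We show, using Hartogs' theorem, that the {\em normalization} of the resulting variety does detect the curvature scale of each sheet. It follows that vector fields of length comparable to $\lambda$ are holomorphic on the relevant part of the normalization. They lift to a functorial resolution, and $M$ is obtained from that resolution by dividing out the scale.

The closest earlier descriptions of induced metrics are the normal forms of Hsiang and Pati \cite{HP}, Grieser \cite{Gr}, and Belotto da Silva, Bierstone, Grandjean, and Milman \cite{BBGM}, in dimensions two and three. We do not use such normal forms. Analysis in arbitrary dimension has mostly relied on Sobolev inequalities and heat kernel bounds \cite{LT,Be}. The curvature scale is the regularity scale of Cheeger and Naber \cite{CN}, and Lohkamp \cite{Lo} used a conformal change of this kind on minimal hypersurfaces. Normalized translates of a polynomial go back to H\"ormander \cite{Ho}. The use of normalization to separate colliding sheets is also the idea behind branchvarieties \cite{AK}. For bubbles of K\"ahler--Einstein metrics, see \cite{Su}.

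\section{Basic concepts}

We first collect the conventions and the known results that we need.

Our manifolds with corners, Lie algebroids, and differentiable groupoids are those of \cite{Ni,NWX}. In particular, every hyperface $H$ has a defining function $x_H$. The anchor is denoted by $q$, the domain and range maps by $d$ and $r$, and $\GR_x=d^{-1}(x)$.

Let $\GR$ be a Hausdorff differentiable groupoid on a compact manifold with corners $M$, with Lie algebroid $A$. A metric on $A$ defines right invariant complete metrics on the fibers $\GR_x$, and hence Sobolev spaces $H^s(\GR_x)$. We denote by $\Psi^m(\GR)$ the space of smooth, right invariant families $P=(P_x)_{x\in M}$ of classical pseudodifferential operators of order $m$ on the fibers, with compactly supported convolution kernels \cite{NWX}. Vector bundles on $M$ are allowed as coefficients and are omitted from the notation. An operator is {\em elliptic} if its principal symbol is invertible on $A^*\smallsetminus0$.

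We shall use the following three results.

\smallskip
{\sc (R) Resolution.} Let $Z$ be an irreducible variety over $\RR$ and $u\ne0$ a regular function on it. There is a projective birational morphism $\beta:\tilde Z\to Z$ over $\RR$, with $\tilde Z$ smooth, such that $u\circ\beta$ vanishes on a divisor with simple normal crossings. It is an isomorphism over the smooth points where $u\neq0$. We obtain $\beta$ by functorial resolution followed by functorial principalization \cite[Theorems 3.35 and 3.36]{Ko}. Then every holomorphic vector field on an open subset of $Z(\CC)$ that preserves the ideal $(u)$ lifts to $\tilde Z(\CC)$; see \cite[Section 4]{GKK}. The lift is tangent to each component of the divisor.

\smallskip
{\sc (A) Amenability.} Suppose there is a sequence of Borel families of probability measures $m^j_x$ on $\GR_x$ such that $\|m^j_{r(\eta)}\cdot\eta-m^j_{d(\eta)}\|\to0$, in total variation, for each arrow $\eta$. Then $\GR$ is (topologically) amenable \cite{Re}.

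\smallskip
{\sc (F) Fredholm conditions.} If $\GR$ is amenable, then every irreducible representation of $C^*(\GR)$ is weakly contained in the regular representation on some $L^2(\GR_x)$ \cite{NP}. The same holds for the reductions of $\GR$ to closed invariant subsets. Suppose also that $\GR$ is the pair groupoid over the interior. Then $P\in\Psi^m(\GR)$ is Fredholm from $H^s$ to $H^{s-m}$ on the interior exactly when it is elliptic and $P_x:H^s(\GR_x)\to H^{s-m}(\GR_x)$ is invertible for all $x\in\partial M$ \cite[Section 4]{CNQ}.

\smallskip
We also use three standard properties of a connected normal complex space. It is locally irreducible. The complement of a proper analytic subset is connected. Locally bounded holomorphic functions on this complement extend holomorphically.

We now describe the spaces to be resolved.

\begin{definition}\label{D.fam}
A {\em compact real family} of relative dimension $n\ge1$ consists of a normal affine variety $V$, a smooth affine variety $T$, and morphisms $\tau:V\to T$ and $f:V\to\Aff^N$, all defined over $\RR$. We require that $V$ and $T$ be geometrically irreducible, that $\tau$ be dominant with $\dim V=\dim T+n$, that $(f,\tau)$ be finite, and that $V(\RR)$ be compact. The {\em absolute case} is the case when $T$ is a point.
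\end{definition}

For example, $V$ may be the normalization of any compact irreducible real algebraic subset of $\RR^N$ of positive dimension. No flatness or equisingularity is assumed.

Let $Y\subset V$ be the open set where $V$ is smooth, $\tau$ is a submersion, and $f$ is an immersion along the fibers of $\tau$. The Gauss map is
$$
\gamma:Y\to\Gr=\Gr(n,N),\qquad \gamma(y)=df(\ker d_y\tau).
$$
The fibers of $Y(\CC)\to T(\CC)$ carry the metric induced by $f$ from $\CC^N$, with second fundamental form $\II$. For $y\in Y(\CC)$, we let $R(y)$ be the supremum of the numbers $s\in(0,1]$ such that the intrinsic ball of radius $s$ about $y$ in its fiber is relatively compact in that fiber and $|\II|\le1/s$ on it. The function $R$ is locally bounded below on $Y(\CC)$. Note that it is defined using the complex fiber even when $y$ is real. We write $g$ for the induced metric on the real fibers.

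\section{A resolution theorem}

We fix a compact real family. The first two lemmas use neither the real structure nor compactness.

Let $\pi:\Aff^N\to\Aff^n$ be a coordinate projection. If $\pi$ is invertible on an $n$-plane $\Pi$, we let $S(\Pi)$ be the $N\times n$ matrix of $(\pi|_\Pi)^{-1}$ and call its entries the {\em slopes} of $\Pi$. Choosing a Pl\"ucker coordinate of maximal modulus, we see that every plane has all slopes of modulus at most $1$ for some $\pi$. In particular, the open sets $O_\pi=\{\Pi:|S_{ij}(\Pi)|<2\text{ for all }i,j\}$ cover $\Gr(\CC)$.

Put $p_\pi=(\pi f,\tau):V\to\Aff^n\times T$. We discard those $\pi$ for which $p_\pi$ is not dominant, since for them $O_\pi$ does not meet the closure of $\gamma(Y)$. Choose distinct real numbers $c_1,c_2>3$ such that no slope $S_{ij}\circ\gamma$ is identically equal to one of them, and let
$$
U_\pi=\{y\in V: p_\pi\text{ is \'etale at }y\text{ and }S_{ij}(\gamma(y))\notin\{c_1,c_2\}\text{ for all }i,j\}.
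$$
This is a dense Zariski open subset of $Y$ containing $\gamma^{-1}(O_\pi)$. We choose a nonzero polynomial $\dsc_\pi\in\RR[T][t_1,\dots,t_n]$ such that, over $\{\dsc_\pi\ne0\}$, the map $p_\pi$ is a finite covering with total space contained in $U_\pi$.

For $y\in U_\pi(\CC)$, the {\em sheet through $y$} is the germ of holomorphic map $\sigma$ with $\sigma(\pi f(y))=y$ and $p_\pi(\sigma(t))=(t,\tau(y))$. Let $\delta_\pi(y)\in(0,\infty]$ be the radius of the largest ball about $\pi f(y)$ to which it extends with values in $U_\pi$.

\begin{lemma}\label{L.scale}
There is a constant $C$ with the following property. If $\gamma(y)\in O_\pi$ and $0<s\le\delta_\pi(y)$, then the sheet through $y$ satisfies $|d(f\sigma)|\le C$ and $|d^2(f\sigma)|\le C/s$ on the ball of radius $s/2$. Moreover, $R\asymp\min(1,\delta_\pi)$ on $\gamma^{-1}(O_\pi)$.
\end{lemma}

\begin{proof}
The entries of $d(f\sigma)$ are the slopes of $\gamma\circ\sigma$. They omit $c_1$ and $c_2$ and have modulus less than $2$ at the center. Schottky's theorem, applied on complex lines through the center, bounds them on the ball of radius $3s/4$. Cauchy's estimate gives the second bound.

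Take $s=\min(1,\delta_\pi(y))$. Since $\pi f$ does not increase lengths, the intrinsic ball of radius $s/2$ about $y$ lies in the image under $\sigma$ of the closed ball of radius $s/2$. This image is compact, and $|\II|\le C/s$ on it. Hence $R(y)\ge s/C'$.

Conversely, $|d\gamma|\le C|\II|$ along the fibers. So there is a fixed $\epsilon>0$ such that all slopes have modulus less than $3$ on the intrinsic ball of radius $\epsilon R(y)$. This ball is relatively compact, lies in $U_\pi$, and $d(\pi f)$ has a uniformly bounded inverse on it. All segments of length less than $\epsilon R(y)/C$ starting at $\pi f(y)$ therefore lift to it. Thus $\delta_\pi(y)\ge\epsilon R(y)/C$.
\end{proof}

By a {\em lift} of a map $\Theta$ we mean a holomorphic map $\sigma$ with values in $U_\pi(\CC)$ such that $p_\pi\sigma=\Theta$. Two lifts on a connected set that agree at one point are equal.

\begin{lemma}\label{L.ext}
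Let $\Lambda$ be a simply connected complex manifold, let $\DD=\{|w|<b\}\subset\CC$, and let $\Theta:\Lambda\times\DD\to\CC^n\times T(\CC)$ be a holomorphic submersion such that $\dsc_\pi\circ\Theta\ne0$ for $b/2<|w|<b$. Then every lift of $\Theta$ over one disc $\{l_0\}\times\DD$ extends to a lift over $\Lambda\times\DD$.
\end{lemma}

\begin{proof}
By the lifting property of coverings, the lift extends to $\Lambda\times\{b/2<|w|<b\}$. Since $p_\pi$ is a local isomorphism on $U_\pi$, it also extends to $\Lambda'\times\{|w|<3b/4\}$ for a small ball $\Lambda'$ about $l_0$. The two extensions agree on the overlap. The union of these two sets is a Hartogs figure and $V$ is affine, so we obtain a holomorphic map $\sigma:\Lambda\times\DD\to V(\CC)$ with $p_\pi\sigma=\Theta$.

We check that $\sigma$ takes values in $U_\pi$. Composing it with a local section of $\Theta$, we obtain a local section of $p_\pi$ through any given value of $\sigma$. The image of this section is an analytic germ of dimension $\dim V$. Since $V(\CC)$ is reduced and locally irreducible, the image is the whole germ of $V(\CC)$, and $p_\pi$ is \'etale there. The functions $S_{ij}\circ\gamma\circ\sigma-c_l$ are therefore holomorphic on $\Lambda\times\DD$. Their reciprocals extend from the Hartogs figure, so they have no zeros.
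\end{proof}

We shall apply this lemma on sets of the following kind. Let $\dsc_*$ be a nonzero polynomial on $\CC^n$. Choose linear coordinates $t=(t',w)$ in which the coefficient of $w^{\deg\dsc_*}$ is not zero. We call $Q=\{|t'|<a,\ |w|<b\}$ {\em admissible} if $\dsc_*$ has no zero on the {\em shell}
$$
\{|t'|\le a,\ b/2\le|w|\le b\}.
$$
Every ball about $0$ contains an admissible set: choose $b$ small and then $a$ small. Every ball is also contained in an admissible set: choose $a$ large and then $b$ large.

We now introduce the scale variable. For each $\pi$, pick a nonzero coefficient of $\dsc_\pi$, and let $h\in\RR[T]$ be the product of these coefficients. Let
$$
Y'=Y\cap\{h\circ\tau\ne0\},\qquad Z^\circ=Y'\times(\Aff^1\smallsetminus0).
$$
Let $\mathcal P$ be the space of polynomials in $t$ of degree at most $\max_\pi\deg_t\dsc_\pi$. Consider the morphism
$$
Z^\circ\to\Gr\times\prod_\pi\PP(\mathcal P),\qquad
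(y,\lambda)\mapsto\Big(\gamma(y),\ \big[\,t\mapsto\dsc_\pi(\pi f(y)+\lambda t,\tau(y))\,\big]_\pi\Big).
$$
We define $Z$ to be the normalization of the closure of its graph in $V\times\Aff^1\times\Gr\times\prod_\pi\PP(\mathcal P)$. Then $Z$ is defined over $\RR$, and $Z\to V\times\Aff^1$ is proper and is an isomorphism over $Z^\circ$. The natural map
$$
J:Z\to\Aff^N\times T\times\Aff^1\times\Gr\times\prod_\pi\PP(\mathcal P)
$$
is finite. The multiplicative group acts on $Z$ by rescaling $\lambda$ and the variable $t$ of the polynomials. In the next three lemmas we work with complex points. Put
$$
\theta(y,\lambda)=|\lambda|/R(y),\qquad (y,\lambda)\in Z^\circ,
$$
and let $W\subset Z$ be the set of points having a neighborhood $\mathcal N$ such that $\theta\asymp1$ on $\mathcal N\cap Z^\circ$. This set is open, is invariant under rescaling, and contains $Z^\circ$.

The next lemma is the main step of the construction.

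\begin{lemma}\label{L.detect}
The closure in $Z$ of the set $\{\theta=1\}$ is contained in $W$.
\end{lemma}

\begin{proof}
Let $z=\lim(y_j,\lambda_j)$, with $|\lambda_j|=R(y_j)$. Choose $\pi$ such that $\gamma(z)\in O_\pi$, and let $[\dsc_*]$ be the $\pi$-th polynomial coordinate of $z$. Fix a set $Q$ admissible for $\dsc_*$. There is a connected neighborhood $\mathcal N$ of $z$ on which $\gamma\in O_\pi$, the function $\lambda$ is bounded, and the $\pi$-th polynomial has no zero on the shell of $Q$. Since $Z$ is normal, $\mathcal N\cap Z^\circ$ is connected.

Say that $(y,\lambda)\in\mathcal N\cap Z^\circ$ {\em splits} if the sheet through $y$ extends to $\pi f(y)+\lambda Q$ with values in $U_\pi$. Let $B\subset\mathcal N\cap Z^\circ$ be a coordinate ball containing a point that splits. Lemma \ref{L.ext} applies to $\Lambda=B\times\{|t'|<a\}$ and
$$
\Theta(y,\lambda,t)=(\pi f(y)+\lambda t,\ \tau(y)).
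$$
The resulting lift sends $(y,\lambda,0)$ to $y$ for one point of $B$, and hence for all. So every point of $B$ splits. By connectedness, either all points of $\mathcal N\cap Z^\circ$ split or none does.

By Lemma \ref{L.scale}, $\delta_\pi(y_j)\ge c|\lambda_j|$ for large $j$. Take $Q$ inside the ball of radius $c$. Then all points near $z$ split, so $\delta_\pi(y)\ge c'|\lambda|$ near $z$. Thus $\theta$ is bounded above near $z$.

If $\lambda(z)\ne0$, then $\theta\ge|\lambda|$ is also bounded below. If $\lambda(z)=0$, then Lemma \ref{L.scale} gives $\delta_\pi(y_j)\le C|\lambda_j|$ for large $j$. Take $Q$ containing the ball of radius $2C$. Then no point near $z$ splits, so $\delta_\pi(y)\le C'|\lambda|$ near $z$, and again $\theta$ is bounded below.
\end{proof}

\begin{lemma}\label{L.interior}
We have $W\cap\{\lambda h\ne0\}=Z^\circ$.
\end{lemma}

\begin{proof}
Let $z\in W$ satisfy $\lambda h\ne0$, and let $y$ be its image in $V$. It suffices to show that $y\in Y$. Choose $\pi$ with $\gamma(z)\in O_\pi$ and points $(y_j,\lambda_j)\in Z^\circ$ tending to $z$. Since $\theta$ is bounded near $z$, we have $\delta_\pi(y_j)\ge c>0$ for large $j$.

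The polynomial $t\mapsto\dsc_\pi(\pi f(y)+t,\tau(y))$ is nonzero because $h(\tau(y))\ne0$. Choose $Q$ admissible for it, inside the ball of radius $c/2$. Choose a ball $T'\subset T(\CC)$ about $\tau(y)$ such that the shell of $Q$ remains free of zeros for all parameters in $T'$. For large $j$, the sheet through $y_j$ is defined on $\pi f(y)+Q$. By Lemma \ref{L.ext}, it extends to a section of $p_\pi$ over $(\pi f(y)+Q)\times T'$ with values in $U_\pi$. There are at most $\deg p_\pi$ such sections, so one of them, say $\sigma$, satisfies $y_j=\sigma(p_\pi(y_j))$ for infinitely many $j$. Hence $y=\sigma(p_\pi(y))\in U_\pi$.
\end{proof}

Let $e_1,\dots,e_n$ be the vector fields on $U_\pi$ that are tangent to the fibers of $\tau$ and project to $\partial/\partial t_1,\dots,\partial/\partial t_n$. They are real and they commute.

\begin{lemma}\label{L.fields}
The vector fields $\lambda e_i$ extend holomorphically to $W\cap\gamma^{-1}(O_\pi)$.
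\end{lemma}

\begin{proof}
Let $z$ be a point of this set. For $(y,\lambda)\in Z^\circ$ near $z$, we have $\delta_\pi(y)\ge c|\lambda|$. The flow $(y_w,\lambda)$ of $\lambda e_i$ is therefore defined, and stays in $Z^\circ$, for complex times $|w|<c/2$. It preserves $\tau$ and $\lambda$. By Lemma \ref{L.scale},
$$
|f(y_w)-f(y)|\le C|\lambda||w|,\qquad |S(\gamma(y_w))-S(\gamma(y))|\le C|w|.
$$
For each projection $\pi'$, the flow changes the corresponding polynomial by translating its variable by $\pi'(f(y_w)-f(y))/\lambda=O(|w|)$. The spaces $\PP(\mathcal P)$ are compact, so $J(y_w,\lambda)$ is within $O(|w|)$ of $J(y,\lambda)$, uniformly for $(y,\lambda)$ near $z$.

Let $u$ be holomorphic near $z$. Since $J$ is finite, $z$ has a relatively compact neighborhood $\mathcal N$, on which $u$ is bounded, such that the compact set $J(\partial\mathcal N)$ does not contain $J(z)$. Hence there is $\epsilon>0$ such that flow lines starting close enough to $z$ cannot leave $\mathcal N$ for $|w|\le\epsilon$. Cauchy's estimate in $w$ gives $|\lambda e_i(u)|\le\epsilon^{-1}\sup_{\mathcal N}|u|$ at their starting points. By normality, $\lambda e_i(u)$ extends holomorphically to a neighborhood of $z$.
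\end{proof}

We can now prove the resolution theorem. In the absolute case $h$ is a nonzero constant, so $Y'=Y$.

\begin{theorem}\label{T.res}
Every connected component $\Omega$ of $Y'(\RR)$ is the interior of a compact manifold with corners $M$ with the following properties.

(i) The maps $f$, $\tau$, and $\gamma$ extend smoothly to $M$. We let $A\subset M\times\RR^N$ be the pull-back by $\gamma$ of the tautological bundle.

(ii) There are integers $n_H\ge0$ such that $\rho=\prod_Hx_H^{n_H}$ satisfies $\rho\asymp R$ on $\Omega$.

(iii) The map $q:A|_\Omega\to T\Omega$ given by $d\tau(qv)=0$ and $df(qv)=\rho v$ extends smoothly to $M$, is tangent to all faces, and is the anchor of a Lie algebroid structure on $A$.

The Euclidean metric of $A$ corresponds under $q$ to $\rho^{-2}g$. In the absolute case, all $n_H$ are positive and $(M,A)$ is a Lie manifold.
\end{theorem}

\begin{proof}
Apply (R) to $Z$ and $u=\lambda h$, and let $\tilde W$ be the set of real points of $\tilde Z$ lying over $W$. It is a real analytic manifold on which $u$ is locally a unit times a monomial. By Lemma \ref{L.interior}, the complement of $\{u=0\}$ in it is $Y'(\RR)\times(\RR\smallsetminus0)$.

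Near a point of $\tilde W$, this complement is a union of open orthants. Each of them is either contained in $\Omega\times\RR_+$ or disjoint from it. Let $\hat M$ be the set of pairs consisting of a point of $\tilde W$ and a germ of orthant at that point contained in $\Omega\times\RR_+$. With the closed orthants as charts, $\hat M$ is a manifold with corners, with interior $\Omega\times\RR_+$, and the map $\hat M\to\tilde W$ is proper. Distinct local hyperfaces at a point lie over distinct components of the divisor. Hence the hyperfaces are embedded and have defining functions.

The generator $\lambda\partial_\lambda$ of rescaling preserves the ideal $(u)$, so it lifts to $\tilde Z$. The lift is complete because $\beta$ is proper. We obtain a smooth action of $\RR_+$ on $\hat M$ that preserves all faces.

This action is proper. Indeed, let $K\subset\hat M$ be open and relatively compact. Then $C^{-1}\le\theta\le C$ at the interior points of $K$. If $sK\cap K$ is not empty, it contains an interior point, and the homogeneity of $\theta$ gives $C^{-2}\le s\le C^2$. A proper action of $\RR_+$ is free. Therefore $M=\hat M/\RR_+$ is a manifold with corners with interior $\Omega$.

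The set $\{(y,R(y)):y\in\Omega\}$ has compact closure in $\tilde Z(\RR)$, because $V(\RR)$ is compact and $\tilde Z\to V\times\Aff^1$ is proper. By Lemma \ref{L.detect}, this closure lies in $\tilde W$. Its preimage in $\hat M$ is thus compact, and has dense image in $M$. Hence $M$ is compact. The maps $f$, $\tau$, and $\gamma$ are smooth and invariant on $\hat M$, which proves (i).

Choose a smooth section of the principal bundle $\hat M\to M$, and let $\rho$ be the pull-back of $\lambda$ by it. Since $\lambda$ divides $u$, it is locally a unit times a monomial. After multiplying the section by a smooth positive function, we have $\rho=\prod x_H^{n_H}$. In the absolute case $\lambda$ vanishes on every hyperface, so $n_H>0$. The section has compact image, so $\rho/R=\theta\asymp1$. This proves (ii).

The sections $v_i=df(e_i)$ extend to a smooth frame of $A$ over $\gamma^{-1}(O_\pi)$. The fields $\lambda e_i$ annihilate $u$. By Lemma \ref{L.fields} and (R), they lift to smooth vector fields on the corresponding open subset of $\hat M$, tangent to all faces. Restrict them to the section and project to $M$. The resulting fields are smooth, tangent to all faces, and equal to $\rho e_i=q(v_i)$ in the interior. By tangency, the functions $b_i=q(v_i)(\rho)/\rho$ are smooth up to the boundary, and
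$$
[\rho e_i,\rho e_j]=b_i\,\rho e_j-b_j\,\rho e_i.
$$
So $q(\Gamma(A))$ is closed under the Lie bracket. Since $q$ is injective over the dense set $\Omega$, this proves (iii). The remaining assertions follow from the definition of $q$.
\end{proof}

\section{An integration theorem}

The general integrability theorems do not provide a Hausdorff or an amenable groupoid. We therefore integrate $A$ directly, using the solvable group
$$
\HH=\{\,\zeta\mapsto\zeta_0+s\zeta:\ \zeta_0\in\RR^N,\ s>0\,\}
$$
of homotheties of $\RR^N$. We keep the notation of Theorem \ref{T.res}.

\begin{theorem}\label{T.int}
The algebroid $A$ is integrated by a Hausdorff, $d$-connected, amenable groupoid $\GR$ with the following properties.

(i) Over $\Omega$, the arrows are the pairs $(y,x)$ of points in the same connected component of a fiber of $\tau$. In the absolute case, they form the pair groupoid $\Omega\times\Omega$.

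(ii) The functions
$$
F(y,x)=\frac{f(y)-f(x)}{\rho(x)},\qquad\hat\rho(y,x)=\frac{\rho(y)}{\rho(x)}
$$
extend smoothly to $\GR$, and $\hat\rho>0$. Let $F_x$ and $\rho_x$ be their restrictions to $\GR_x$. Then $F_x:\GR_x\to\RR^N$ is an immersion with Gauss map $\gamma\circ r$. If $g_x$ is the metric it induces, then the right invariant metric of $\GR_x$ is $\rho_x^{-2}g_x$.

(iii) The image of $F_x$ lies in a real algebraic set of dimension $n$. The cardinality of its fibers is bounded independently of $x$.

(iv) Every isotropy group maps to $\HH$ with finite kernel.
\end{theorem}

\begin{proof}
For $y\in\Omega$, let $\alpha(y)\in\HH$ be the map $\zeta\mapsto f(y)+\rho(y)\zeta$. Evaluating $\alpha^{-1}d\alpha$ on $q(v)$ gives
$$
\omega(v)=\big(v,\ q(v)(\rho)/\rho\big)\in\RR^N\oplus\RR=\operatorname{Lie}(\HH).
$$
The map $\omega$ is smooth and fiberwise injective on all of $A$. So the vectors $(q(v),\kappa\,\omega(v))$, with $v\in A$ and $\kappa\in\HH$, form a sub-bundle of rank $n$ of $T(M\times\HH)$. It is tangent to all faces and invariant under left multiplication by $\HH$. Over the interior, it is the vertical bundle of the submersion
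$$
\Phi(y,\kappa)=(\kappa\,\alpha(y)^{-1},\tau(y)).
$$
By continuity, it is involutive everywhere. It thus defines a regular foliation, whose charts are products of an open subset of $\RR^n$ with a transversal with corners.

We claim that the holonomy groupoid of this foliation is Hausdorff. Let $\varphi$ be the holonomy map of a loop, defined on a small transversal with connected interior. By the criterion of \cite{Wi}, it suffices to show that $\varphi$ is the identity if it is so on a nonempty open set. On the interior of the transversal, $\Phi$ is a local diffeomorphism and $\Phi\circ\varphi=\Phi$. The fixed point set of $\varphi$ is therefore open and closed in the interior. The claim follows by connectedness and density.

The group $\HH$ acts freely and properly on the holonomy groupoid. Let $\GR$ be the quotient groupoid. As a manifold, it consists of the holonomy classes of leafwise paths starting in $M\times\{1\}$. An arrow $\xi$ is a class of paths from $(d(\xi),1)$ to a point $(r(\xi),b(\xi))$. The map $b:\GR\to\HH$ is smooth and satisfies $b(\xi\eta)=b(\eta)b(\xi)$.

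The Lie algebroid of $\GR$ is $A$ as an anchored bundle. The brackets agree because $q$ is injective on a dense set. For $x\in\Omega$, the leaf through $(x,1)$ consists of the points $(y,\alpha(x)^{-1}\alpha(y))$, with $y$ in the component of $x$ in its fiber. It has no holonomy, being a component of a fiber of $\Phi$. This proves (i).

Write $b(\xi)(\zeta)=F(\xi)+\hat\rho(\xi)\zeta$. This gives the extensions in (ii). Identify $v\in A_{r(\xi)}$ with a tangent vector to $\GR_x$ at $\xi$ by right translation. Then $dF_x(v)=\rho_x(\xi)v$ for interior $x$, and hence for all $x$. This proves (ii).

Let $d_0=\max_\pi\deg p_\pi$. We claim that
\begin{equation}\label{e.mult}
\pi F_x\text{ is at most $d_0$-to-one on the set where it is a local diffeomorphism.}
\end{equation}
Indeed, take $l$ distinct points of this set with the same image. They have disjoint neighborhoods in $\GR$. By the implicit function theorem, they persist for interior points $y$ near $x$. They then give $l$ distinct \'etale points in one fiber of $p_\pi$, so $l\le d_0$. As $F_x$ is an immersion, its fibers have at most $\binom Nn d_0$ points. This also proves (iv), since the kernel of $\xi\mapsto b(\xi)^{-1}$ on the isotropy group at $x$ lies in $F_x^{-1}(0)$.

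By B\'ezout's theorem, the $n$-dimensional components of the fibers of $\tau$ have bounded total degree. Hence, for every linear map $\ell:\RR^N\to\RR^{n+1}$ and every $y\in\Omega$, some polynomial of norm one and of bounded degree vanishes on $\ell F_y(\GR_y)$. Letting $y\to x$ and passing to a subsequence, we find a nonzero polynomial vanishing on $\ell F_x(\GR_x)$. Since $\ell$ is arbitrary, the Zariski closure of $F_x(\GR_x)$ has dimension $n$. This proves (iii).

It remains to prove amenability. Let $K\subset\HH$ be compact, let $x\in M$ and $\kappa\in\HH$, and write $\kappa b(\xi)(\zeta)=F'(\xi)+\rho'(\xi)\zeta$ for $\xi\in\GR_x$. The invariant metric is $\rho'^{-2}$ times the metric induced by $F'=\kappa\circ F_x$. On the set $\{\kappa b(\xi)\in K\}$, the functions $F'$ and $1/\rho'$ are bounded in terms of $K$. The volume density induced by $F'$ is at most the sum of those pulled back by the maps $\pi F'$. By \eqref{e.mult}, this set therefore has invariant volume at most a constant $C(K)$, independent of $x$ and $\kappa$.

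Exhaust $\HH$ by compact sets $K_i$ and put $\chi=\sum_i2^{-i}(1+C(K_i))^{-1}1_{K_i}$. Let $m_{x,\kappa}$ be the probability measure on $\GR_x$ whose density with respect to the invariant volume is proportional to $\chi(\kappa b(\xi))$. For every arrow $\eta$,
$$
m_{r(\eta),\,\kappa b(\eta)}\cdot\eta=m_{d(\eta),\,\kappa}.
$$
Since $\HH$ is amenable, it carries probability measures $\mu_j$ with $\|\mu_j\kappa-\mu_j\|\to0$ for all $\kappa$. The Borel families $m^j_x=\int m_{x,\kappa}\,d\mu_j(\kappa)$ satisfy
$$
\|m^j_{r(\eta)}\cdot\eta-m^j_{d(\eta)}\|\le\|\mu_jb(\eta)-\mu_j\|\to0.
$$
By (A), the groupoid $\GR$ is amenable.
\end{proof}

Since $\GR$ is Hausdorff and $d$ is a submersion, every compact subset of $\GR_x$ has a product neighborhood. Thus, if $x_j\in\Omega$ tends to $x\in M$, the rescaled fibers $(\GR_{x_j},\rho(x_j)^{-2}g,x_j)$ converge to $(\GR_x,g_x,x)$ smoothly on compact sets, together with their immersions. The limit is maximal, because it is complete for $\rho_x^{-2}g_x$. As $M$ is compact, every sequence has a subsequence converging in this way. We call the spaces $(\GR_x,g_x)$, $x\in\partial M$, the {\em bubbles}.

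\section{Applications to elliptic operators}

We first consider the absolute case. We write $H^s$ for the Sobolev spaces of $(\Omega,\rho^{-2}g)$.

\begin{theorem}\label{T.fred}
Let $P\in\Psi^m(\GR)$ and $a,s\in\RR$. Then $P:\rho^aH^s\to\rho^aH^{s-m}$ is Fredholm exactly when $P$ is elliptic and
$$
P_x:\rho_x^aH^s(\GR_x)\to\rho_x^aH^{s-m}(\GR_x)
$$
is invertible for every $x\in\partial M$.
\end{theorem}

\begin{proof}
The convolution kernel of $\rho^{-a}P\rho^a$ is that of $P$ times the smooth, multiplicative function $\hat\rho^{-a}$. So this operator belongs to $\Psi^m(\GR)$ and induces $\rho_x^{-a}P_x\rho_x^a$ on $\GR_x$. By Theorem \ref{T.int}, we may apply (F) to it.
\end{proof}

To treat geometric operators, we identify $T\Omega$ with $A|_\Omega$ by means of $df$, and $T\GR_x$ with $r^*A$ by means of $dF_x$. These identifications are isometric for $g$ and $g_x$.

\begin{corollary}\label{C.geom}
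Let $D$ be the operator $d+d^*$ of $g$, or the Laplacian on forms of a fixed degree, and let $m$ be its order. Then $\rho^mD$ is an elliptic element of $\Psi^m(\GR)$. The map $D:\rho^aH^s\to\rho^{a-m}H^{s-m}$ is Fredholm exactly when the same operator on every bubble $(\GR_x,g_x)$ is invertible from $\rho_x^aH^s(\GR_x)$ to $\rho_x^{a-m}H^{s-m}(\GR_x)$.
\end{corollary}

\begin{proof}
The Levi-Civita connection of an immersed submanifold of $\RR^N$ is the pull-back of the tautological connection by the Gauss map. For $g$, it therefore extends to a smooth connection $\nabla$ on $A\to M$, and for $g_x$ it is $r^*\nabla$. In a local orthonormal frame $v_i$ of $A$, we have
$$
\rho(d+d^*)=\sum_i\operatorname{cl}(v_i)\nabla_{q(v_i)},
$$
where $\operatorname{cl}$ is Clifford multiplication. This operator is elliptic and induces $\rho_x(d+d^*)$ on $\GR_x$. The case of the Laplacian follows by composition and conjugation by $\rho$. Now apply Theorem \ref{T.fred}.
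\end{proof}

We now return to families. For $y\in\Omega$, the operator $P_y$ acts on the component through $y$ of a fiber of $\tau$. The parameter $\tau_0$ in the next theorem may be an arbitrary degenerate value.

\begin{theorem}\label{T.lim}
Let $P\in\Psi^m(\GR)$ be elliptic, let $s\in\RR$, and let $\tau_0\in\tau(M)$. The following are equivalent.

(a) The operators $P_y:H^s(\GR_y)\to H^{s-m}(\GR_y)$, for $y\in\Omega$ with $\tau(y)$ near $\tau_0$, have uniformly bounded inverses.

(b) The operator $P_x$ is invertible for every $x\in M$ with $\tau(x)=\tau_0$.
\end{theorem}

\begin{proof}
Let $\overline\Psi$ be the norm closure of $\Psi^0(\GR)$. It is an extension of the algebra of continuous symbols by $C^*(\GR)$. After composing $P$ with powers of $1+\Delta_A$, where $\Delta_A$ is the Laplacian of the invariant metric, we may assume that $m=s=0$ and $P\in\overline\Psi$; see \cite{LN,Va,CNQ}.

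Assume (a). For $u\in C_c^\infty(\GR)$, the norms of $u$, $P_xu$, and $P_x^*u$ in $L^2(\GR_x)$ are continuous in $x$. The uniform lower bounds for $P_y$ and $P_y^*$ thus pass to the limit, which gives (b).

Assume (b). An irreducible representation of $\overline\Psi$ either factors through the symbol or extends one of $C^*(\GR)$. By (F), an element of $\overline\Psi$ is therefore invertible if its symbol and all its regular representations are. Choose a smooth function $\psi\ge0$ on $T(\RR)$ vanishing only at $\tau_0$. Since $\psi\circ\tau$ acts as a scalar on each fiber, the criterion applies to $P^*P+\psi\circ\tau$ and to $PP^*+\psi\circ\tau$. Both are thus bounded below by some $\epsilon>0$. Hence $P_y^*P_y\ge\epsilon/2$ and $P_yP_y^*\ge\epsilon/2$ whenever $\psi(\tau(y))<\epsilon/2$.
\end{proof}

\section{Applications to projective varieties}

Let $X\subset\PP^\nu$ be as in the Introduction. Let $\hat X$ be its normalization and $\hat X^c$ the complex conjugate variety. The map
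$$
\iota([z],[z'])=\Big(z_iz'_j\Big/\sum\nolimits_lz_lz'_l\Big)_{i,j}
$$
embeds the open set $\{\sum z_lz_l'\ne0\}\subset\PP^\nu\times\PP^\nu$ as the closed subvariety of idempotent matrices of rank one. Let $V\subset\hat X\times\hat X^c$ be the preimage of this open set, and let $f$ be the induced map to the space of matrices. Then $V$ is normal, irreducible, and affine, and $f$ is finite.

We give $V$ the real structure that conjugates and exchanges the two factors, and the space of matrices the real structure whose real points are the Hermitian matrices. We obtain a compact real family over a point, with $n=2k$, $V(\RR)=\hat X(\CC)$, and $Y(\RR)=X_0$. The Hilbert--Schmidt norm induces the Fubini--Study metric, suitably normalized.

\begin{proposition}\label{P.opt}
(i) We have $R\asymp R_X$ on $X_0$.

(ii) Let $\rho'>0$ be a bounded smooth function on $X_0$. Suppose that $g'=\rho'^{-2}g$ is complete, and that its curvature and the first two covariant derivatives of $\log\rho'$ are bounded with respect to $g'$. Then $\rho'\le CR_X$.
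\end{proposition}

\begin{proof}
(i) Fix a compact neighborhood of the real locus in the domain of $\iota$. On it, the metric induced by $\iota$ is uniformly equivalent to the product Fubini--Study metric, their connections differ by a bounded tensor, and $\iota$ has bounded second fundamental form. Hence $1+|\II|$ changes by a bounded factor if we regard $Y(\CC)\subset X_0\times X_0^c$ as immersed in $\PP^\nu\times\PP^\nu$ instead of in the space of matrices. Balls in a product lie between products of balls of comparable radii. So, at real points, $R$ is comparable to the scale defined in the same way by the immersion $X_0\to\PP^\nu$.

For this immersion, the Gauss equation gives $|\Rm|\le C(1+|\II|^2)$. It also shows that the scalar curvature is a constant minus $|\II|^2$, since $X_0$ is a complex submanifold. Thus $1+|\Rm|\asymp1+|\II|^2$, and (i) follows.

(ii) The formula for a conformal change gives $|\Rm|_g\le C\rho'^{-2}$. Also, $|d\rho'|_g=|d\log\rho'|_{g'}\le C$. So $\rho'\asymp\rho'(x)$ on the $g$-ball of radius $c\rho'(x)$ about $x$, for a fixed small $c$. This ball is bounded for $g'$, hence relatively compact, and $|\Rm|_g\le C\rho'(x)^{-2}$ on it.
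\end{proof}

\begin{proof}[Proof of Theorem \ref{T.main}]
The manifold $X_0$ is connected. Theorems \ref{T.res}, \ref{T.int}, and \ref{T.fred}, applied with $\Omega=X_0$, give (i), (iii), and (iv). A Lie manifold is complete and has bounded curvature \cite{ALN1}, and each $dx_H/x_H$ is a smooth section of the dual of its Lie algebroid. So (ii) follows from Proposition \ref{P.opt}.
\end{proof}

By continuity, each fiber of $A$ is a complex subspace of a tangent space of $\PP^\nu$. Since $f$ is constant on the boundary orbits, each bubble is a complex manifold, immersed holomorphically by $F_x$ in $T_{f(x)}\PP^\nu$. The proof of Corollary \ref{C.geom} then applies also to $\bar\partial+\bar\partial^*$.

\begin{definition}\label{D.cyl}
A bubble $\GR_x$ is {\em cylindrical} if it contains an open subset biholomorphic to $\CC^{k-1}\times\mathcal C$, where $\mathcal C$ is a compact Riemann surface minus a finite set, such that:

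(i) $F_x(t',w)=Lt'+\psi(w)$ on this subset, with $L$ complex linear;

(ii) $\rho_x$ is bounded on $\CC^{k-1}\times K$ for some nonempty open set $K\subset\mathcal C$.
\end{definition}

To prove Theorem \ref{T.lap}, we work in an affine chart $\CC^\nu\subset\PP^\nu$. We apply Lemmas \ref{L.scale} and \ref{L.ext} to the part of $\hat X$ over this chart, with $n=k$ and with $f$ now denoting the map to $\CC^\nu$. Over a bounded subset of the chart, the Euclidean and Fubini--Study metrics are equivalent, and the corresponding scale $R$ is comparable to $\rho$, as in Proposition \ref{P.opt}. The rescaled limits of $f$ are the maps $F_x$, up to a complex linear isomorphism.

We take $\dsc_\pi$ square-free. Choose a finite set $\mathcal E\subset\CC^k$ such that the top homogeneous part of $\dsc_\pi$ vanishes nowhere on $\mathcal E$, and no nonzero form of degree at most $\deg\dsc_\pi$ vanishes on all of $\mathcal E$. For $e\in\mathcal E$, the polynomials $\dsc_\pi$ and $\partial_e\dsc_\pi$ have no common factor. Hence the algebraic set
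$$
\Sigma_\pi=\bigcup_{e\in\mathcal E}\{\dsc_\pi=\partial_e\dsc_\pi=0\}\subset\CC^k
$$
is empty or has complex codimension at least two.

\begin{lemma}\label{L.cyl}
Suppose that no bubble is cylindrical. Over a bounded subset of the chart, at the points $y$ where all slopes relative to $\pi$ have modulus at most $1$, we have
$$
\delta_\pi(y)\ge c\min\big(1,\dist(p_\pi(y),\Sigma_\pi)\big).
$$
\end{lemma}

\begin{proof}
Otherwise there are such points $y_j$ with $\delta_j=\delta_\pi(y_j)\to0$ and $\dist(p_\pi(y_j),\Sigma_\pi)/\delta_j\to\infty$. We pass to subsequences freely. We may assume that $y_j\to x\in\partial M$ and that $\rho(y_j)/\delta_j$ has a positive limit. We use the rescaled coordinate $t=(p_\pi-p_\pi(y_j))/\delta_j$. In it, suitable multiples $\dsc_j$ of $\dsc_\pi$ converge to a nonzero polynomial $\dsc_*$.

Choose $e\in\mathcal E$ at which the top part of $\dsc_*$ is not zero, and coordinates $(t',w)$ with $\partial_w=\partial_e$. Let $Q$ be any large admissible set. For large $j$, the zeros of $\dsc_j$ in $Q$ are simple in $w$, so they form disjoint graphs of holomorphic functions of $t'$. In the limit, the roots of $\dsc_*$ are entire functions of $t'$. They have at most linear growth, so they are affine. By Hurwitz's theorem, any two of them coincide or never meet. After a linear change of coordinates, the zero set of $\dsc_*$ is therefore $\CC^{k-1}\times\Xi$, with $\Xi\subset\CC$ finite.

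Choose a small disc $K\subset\CC\smallsetminus\Xi$, with center $w_0$, so close to $0$ that the slopes of the sheet through $y_j$ have modulus at most $3/2$ over $\{0\}\times K$. This is possible by Lemma \ref{L.scale}. Let $y_j'$ be the point of that sheet over $(0,w_0)$.

Exhaust $\CC^{k-1}\times(\CC\smallsetminus\Xi)$ by relatively compact domains with the same fundamental group. Over each of them, $p_\pi$ is a covering of bounded degree for large $j$. A finitely generated group has finitely many subgroups of a given index, so we may assume that the pointed component through $y_j'$ is independent of $j$. We obtain a finite connected covering $\mathcal C\to\CC\smallsetminus\Xi$ and injective lifts $\sigma_j$ of the projection, defined on domains exhausting $\CC^{k-1}\times\mathcal C$. We regard $K$ as a neighborhood of the base point of $\mathcal C$.

The slopes of $\gamma\circ\sigma_j$ omit $c_1$ and $c_2$ and are bounded at the base point. By Montel's theorem, we may assume that they converge locally uniformly. Each limit is constant or omits two values, and hence is independent of $t'$, by Picard's theorem. So the maps $(f\sigma_j-f(y_j))/\delta_j$ converge to an immersion whose differential is independent of $t'$. It has the form $Lt'+\psi(w)$.

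This smooth convergence gives $R\circ\sigma_j\ge c\,\delta_j$ on each compact set. The $\sigma_j$ are therefore locally uniformly Lipschitz for the metric $\rho^{-2}g$, and the arrows $(\sigma_j(\cdot),y_j)$ converge to a map $\CC^{k-1}\times\mathcal C\to\GR_x$. It is a local biholomorphism and a limit of injective maps, hence an open embedding. Condition (i) of Definition \ref{D.cyl} holds.

To check condition (ii), choose $b$ so large that $\Xi\cup K\subset\{|w|<b/2\}$ and that $\{|t'|<b,\ |w|<b\}$ contains the ball of radius $2$. Choose $b'$ larger than the Euclidean diameter of $\{0\}\times\{|w|<b\}$. Fix $(t_1',w_1)\in\CC^{k-1}\times K$, and suppose that $\delta_\pi(\sigma_j(t_1',w_1))>b'\delta_j$ for arbitrarily large $j$. The sheet through this point then extends over the disc $\{t_1'\}\times\{|w|<b\}$. By Lemma \ref{L.ext}, for large $j$ it extends over the admissible set $\{|t'|<b+|t_1'|,\ |w|<b\}$. By uniqueness of lifts, it passes through $y_j'$, and hence through $y_j$. This gives $\delta_j\ge2\delta_j$, which is absurd.

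So $\delta_\pi(\sigma_j(t_1',w_1))\le b'\delta_j$ for large $j$. The limiting slopes are independent of $t'$, so these points eventually lie in $\gamma^{-1}(O_\pi)$. Lemma \ref{L.scale} now bounds $\rho_x(t_1',w_1)$ independently of $(t_1',w_1)$. Thus $\GR_x$ is cylindrical, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.lap}]
(a)$\Rightarrow$(b). By a partition of unity on $\PP^\nu$, we may assume that $u$ is supported over a bounded subset of an affine chart, and use the Euclidean metric. Where the slopes relative to $\pi$ have modulus at most $1$, the volume form is comparable to the one pulled back by $p_\pi$. By Lemmas \ref{L.scale} and \ref{L.cyl}, it is then enough to prove, for each $\pi$ with $\Sigma_\pi\neq\emptyset$, that
\begin{equation}\label{e.hardy}
\int_{\CC^k}\frac{v^2}{\dist(t,\Sigma_\pi)^2}\le C\int_{X_0}|du|^2,\qquad
v(t)^2=\sum_{p_\pi(y)=t}|u(y)|^2.
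\end{equation}

If two Hermitian metrics satisfy $g_1\le g_2$, then $|du|^2_{g_1}d\mathrm{vol}_{g_1}\le|du|^2_{g_2}d\mathrm{vol}_{g_2}$, as one sees by diagonalizing. Apply this to the metric pulled back by $p_\pi$ and the induced metric. We get $\int|dv|^2\le\int_{X_0}|du|^2$, the first integral being over $\{\dsc_\pi\ne0\}$. A complex hypersurface is removable for $H^1$, so $v\in H^1(\CC^k)$.

Since $\Sigma_\pi$ has real codimension at least four, the part of any ball of radius $s$ within distance $\epsilon s$ of $\Sigma_\pi$ has volume at most $C\epsilon^4s^{2k}$ \cite{Wo}. Hence the average of $\dist(t,\Sigma_\pi)^{-3}$ over the ball is at most $Cs^{-3}$. The Fefferman--Phong inequality \cite{Fe} states that $\int Uv^2\le C\int|dv|^2$ if $U\geq0$ and, for some $p>1$, the average of $U^p$ over every ball of radius $s$ is at most $Cs^{-2p}$. With $p=3/2$, it gives \eqref{e.hardy}.

(b)$\Rightarrow$(a). Let $x\in\partial M$ and $u\in C_c^\infty(\GR_x)$. Extend $u$ to an element of $C_c^\infty(\GR)$, apply (b) on $\GR_y=X_0$, and let $y\to x$. Since $\rho(y)\to0$, rescaling gives
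$$
\int\rho_x^{-2}|u|^2\le C\int|du|^2\qquad\text{on }(\GR_x,g_x).
$$
Suppose that $\GR_x$ is cylindrical. After translating $t'$ by a holomorphic function of $w$, we may assume that $\psi$ is orthogonal to the image of $L$. The metric on $\CC^{k-1}\times\mathcal C$ is then a product. Points of a Riemann surface have zero capacity, so for each $\epsilon>0$ there is $\chi\in C_c^\infty(\mathcal C)$, equal to $1$ on a fixed disc in $K$, with $\int|d\chi|^2<\epsilon$. Take $u=\phi(t'/l)\chi(w)$, with $\phi$ a fixed bump function. Dividing by $l^{2k-2}$ and letting $l\to\infty$, we obtain $c\le C\epsilon$ with $c>0$ independent of $\epsilon$. This is impossible.

(b)$\Leftrightarrow$(c). Since $|d\rho|_g$ is bounded, $\rho^{1-k}H^1$ is the completion of $C_c^\infty(X_0)$ for the squared norm $\int(|du|^2+\rho^{-2}|u|^2)$. Its dual under the $L^2(g)$ pairing is $\rho^{-1-k}H^{-1}$. The operator $\Delta+1$ between these spaces is given by the bounded, nonnegative form $\int(|du|^2+|u|^2)$. It is an isomorphism exactly when this form is coercive, which is (b). Elliptic regularity and duality extend invertibility to all $s$. It persists for nearby $a$ because $\rho^{2-a}(\Delta+1)\rho^a$ depends continuously on $a$.
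\end{proof}

We close with an example. Suppose that $k\ge2$ and that $X$ has a single singular point, given in an affine chart by
$$
z_1^2+\dots+z_k^2=w^l,\qquad l\ge3.
$$
The tangent cone is singular along a line, so this point is not modeled on a cone with smooth link. Magnify $X$ by $|z|^{-1}$ about points $(z,w)\in X$ tending to the origin. Since $|w|^l\le|z|^2$, the limits are the hypersurfaces
$$
\{\zeta_1^2+\dots+\zeta_k^2=\epsilon\}\times\CC,\qquad|\epsilon|\le1,
$$
based at regular points with $|\zeta|=1$.

If $k\ge3$, none of them is flat. Hence $\rho\asymp|z|$ near the origin, which can be much smaller than the distance to the singular point, and the bubbles are immersed in these hypersurfaces. The only direction common to all their tangent planes is the $w$-axis, so no bubble is cylindrical. If $k=2$, the limits with $\epsilon\ne0$ are cylindrical bubbles. By Theorem \ref{T.lap}, the isomorphism theorem holds for these singularities exactly when $k\ge3$.

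\end{document}
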